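# Sum-of-squares on 3-SAT is as hard as semidefinite programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $d\ge3$, deciding whether a 3-CNF has a degree-$d$ sum-of-squares (SOS) refutation is polynomial-time equivalent to exact semidefinite feasibility. It is just as hard to distinguish degree 3 from polynomially large degree. Unconditionally, there are 3-CNFs with constant-degree SOS and polynomial calculus refutations for which every refutation in either system, of any degree, needs exponentially many bits. This answers a question of Hakoniemi. Both results come from an encoding of real quadratic equations by 3-CNFs that turns approximate real solutions into approximate pseudoexpectations.

## 1. Introduction

### Previous results

A degree-$d$ SOS proof in $n$ variables is a solution of a semidefinite program (SDP) of size $n^{O(d)}$. O'Donnell [O] observed that this does not make the proof easy to find, because its coefficients may have to be doubly exponential. Raghavendra and Weitz [RW] gave an example with Boolean variables. Hakoniemi [H] gave a system in $n$ Boolean variables with degree-2 refutations in SOS and in polynomial calculus over $\mathbb Q$ (PC), all of whose refutations need $2^{\Omega(\sqrt n)}$ bits.

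The Boolean examples rely on long knapsack equations. They leave two problems open for propositional formulas.

1. **Does the blow-up occur for CNFs?** This is Hakoniemi's question. Bortolotti, Mastrolilli and Vargas [BMV] rule it out for several classes of constraints, and note that this appears to support the hypothesis that CNFs have no bit-complexity issue.
2. **How hard is it to decide whether a constraint satisfaction instance has a degree-$d$ SOS refutation?** This is the problem SOS-CSP of [BMV], who solve it in polynomial time for languages of bounded width.

Further tractable classes appear in [BM, Ma]. On the negative side, Göös et al. [G+] prove singly exponential coefficient lower bounds for CNFs in the weaker Sherali–Adams system. Such coefficients still have polynomial bit length.

### New results

Let SDF be exact semidefinite feasibility in the Turing model: given symmetric integer matrices $Z_i$ and integers $b_i$, is there a real $X\succeq0$ with $\langle Z_i,X\rangle=b_i$ for all $i$? SDF is not known to be in NP. It is at least as hard as comparing integers given by arithmetic circuits [TV].

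**Theorem A.** For every fixed $d\ge3$, deciding whether a 3-CNF has an SOS refutation of degree at most $d$ is polynomial-time many-one equivalent to SDF. Moreover, there are $\delta>0$ and a polynomial-time map from SDF instances to 3-CNFs $F$ such that:

- if the instance is infeasible, $F$ has an SOS refutation of degree 3;
- if it is feasible, $F$ has no SOS refutation of degree at most $|F|^\delta$.

Here $|F|$ is the number of clauses. Thus SOS-CSP is in P if and only if SDF is. We do not decide whether SDF is in P. The next theorem is unconditional.

**Theorem B.**

(a) There is an explicit infinite family of 3-CNFs $F$ with SOS and PC refutations of constant degree and polynomial monomial size, such that every SOS or PC refutation has bit size $2^{|F|^{\Omega(1)}}$.

(b) For all $a\ge1$ and $0<\xi<1$ there is $d=O(a/\xi)$ with the following property. For all large $n$, some CNF of width at most $d$ in $n$ variables has an SOS refutation of degree at most $d$, but each of its SOS refutations with fewer than $2^{n^{1-\xi}}$ distinct terms has a coefficient of magnitude at least $2^{2^{n^a}}$.

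(c) There are CNFs in $n$ variables, of width $O(\log n)$ and size $n^{O(1)}$, with SOS and PC refutations of monomial size $n^{O(1)}$, such that every SOS or PC refutation has bit size $2^{\Omega(n)}$.

By (a), no polynomial-time algorithm can write out, with binary coefficients, a refutation of every 3-CNF that has one of a suitable constant degree. Parts (b) and (c) are optimal up to constants in the top exponent (Section 6.4).

We also classify the decision problem for PC. EquSLP asks whether an arithmetic circuit over $+,-,\times$ with the single input 1 evaluates to zero. It is equivalent to polynomial identity testing for arithmetic circuits [ABKM].

**Theorem C.** For every fixed $d\ge3$, deciding whether a 3-CNF has a PC refutation of degree at most $d$ is polynomial-time Turing equivalent to EquSLP.

### The idea

Cibulka, Matoušek and Paták [CMP] force huge solutions in a very restricted family of SDPs. They hide repeated squaring in a chain of tangent parabolas, obtaining an infeasible interpolation problem doubly exponentially close to a feasible one. Evaluating any infeasibility certificate on the nearby feasible instance shows that the certificate is huge. Repeated squaring in SDPs goes back to Khachiyan and also underlies [O, RW, H].

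We carry out this plan for CNFs. The obstacle is that an unsatisfiable CNF is never very close to satisfiable: every distribution on assignments violates some clause with probability at least $1/|F|$. The nearby feasible object must therefore be a pseudoexpectation.

As in [RW, H], we store real numbers as fractional cardinalities, using Grigoriev's knapsack functional. We then express each equation by clauses asserting that a bijection exists. The main new step, Theorem 3, shows that the bijections preserve positivity up to an error proportional to the error in the real equations.

## 2. Proof systems and models

A *literal* is $v$ or $1-v$, for a Boolean variable $v$. A *term* is a product of literals, and its degree is the number of factors. Polynomials are written as linear combinations of distinct terms, and $\|h\|_1$ is the sum of the absolute values of the coefficients. Identities are identities of functions on the Boolean cube. We identify a clause $C$ with the term that equals 1 exactly when the clause is false.

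An *SOS refutation* of $F$ is an identity with real coefficients
$$-1=\sum_i\lambda_i g_i^2+\sum_{C\in F}h_C\,C,\qquad\lambda_i\ge0.$$
Its degree is the maximum of the numbers $2\deg g_i$ and $\deg h_C+\deg C$. It is *basic* if the $g_i$ are affine and the $h_C$ are constants. A basic refutation of a 3-CNF has degree at most 3.

A *PC refutation* is a sequence of rational polynomials ending in 1. Each line equals a clause, a linear combination of two earlier lines, or a literal times an earlier line $p$. The degree is the largest degree of a line, where a multiplication counts as degree $\deg p+1$.

*Monomial size* is the total number of terms. For rational coefficients, *bit size* is the length of the refutation with all coefficients and scalars written in binary.

These conventions allow negated variables and make the Boolean axioms free, which only strengthens the lower bounds. Our upper bounds have degree $O(1)$ or $O(\log n)$, so writing out the Boolean axioms costs only a polynomial factor.

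A **$(D,\varepsilon)$-model** of $F$ is a linear functional $E$ on the real functions on the cube such that
$$E[1]=1,\qquad E[g^2]\ge0\ \text{ if }\deg g\le D,\qquad E[C]\le\varepsilon\ \text{ for all }C\in F.$$
The first two conditions imply *local positivity*: if $f\ge0$ depends on at most $D$ variables, then $E[f]=E[(\sqrt f)^2]\ge0$. Hence $|E[f]|\le\max|f|$ for every $f$ depending on at most $D$ variables.

**Lemma 1.** Let $F$ have width at most $D$ and a $(D,\varepsilon)$-model.

(i) Every SOS refutation of degree at most $D$ satisfies $\varepsilon\sum_C\|h_C\|_1\ge1$.

(ii) Every PC refutation of degree at most $D$, with $s$ lines and scalars of magnitude at most $B\ge1$, satisfies $(2B)^s\sqrt\varepsilon\ge1$.

In particular, if $\varepsilon=0$ there are no such refutations.

*Proof.* For a term $\tau$ of $h_C$, local positivity gives $0\le E[\tau C]\le E[C]\le\varepsilon$. Applying $E$ to the refutation proves (i).

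For (ii), $\|p\|=E[p^2]^{1/2}$ is a seminorm in degree at most $D$, and $\|C\|\le\sqrt\varepsilon$. If $l$ is a literal and $\deg p<D$, the identity $p^2=(lp)^2+((1-l)p)^2$ gives $\|lp\|\le\|p\|$. By induction, line $i$ has seminorm at most $(2B)^i\sqrt\varepsilon$. The last line has seminorm 1. ∎

Write $(\rho)_s=\rho(\rho-1)\cdots(\rho-s+1)$ and $x_S=\prod_{i\in S}x_i$. We use two published results.

**Knapsack theorem** (Grigoriev [Gr1]). Let $t$ be a nonnegative integer and $\rho$ a real number with $t\le\rho\le n-t$. The linear functional on functions on $\{0,1\}^n$ given by $x_S\mapsto(\rho)_{|S|}/(n)_{|S|}$ is nonnegative on squares of polynomials of degree at most $t$.

**Radius bound** (Porkolab and Khachiyan [PK]). There is a polynomial $\pi$ such that every feasible SDF instance of length $\Lambda$ has a solution with entries of magnitude at most $2^{2^{\pi(\Lambda)}}$.

## 3. Encoding real quadratic equations

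### 3.1 The formula

Let $Q=(q_c)_c$ be a finite list of integer polynomials of degree at most 2 in real variables $u_1,\dots,u_k$. Its *weight* is $W=k+\sum_c(1+\|q_c\|_1)$. Fix an integer $D\ge3$ and put $\nu=9D$.

For each $i$, take a block of Boolean variables $x_{i,1},\dots,x_{i,2\nu}$ and set
$$U_i=\sum_t x_{i,t}-\nu.$$
Expand $q_c(U)$ as a sum of signed monomials $\pm x_S$ with $|S|\le2$, allowing repetitions. Rewrite each $-x_S$ as $(1-x_S)-1$. Then add and subtract $2D$ copies of 1. This gives
$$q_c(U)=\sum_{a\in A_c}\ell_a(x)-T_c,\tag{1}$$
where each $\ell_a$ is a $\{0,1\}$-valued function of at most two variables, $T_c$ is an integer, and
$$2D\le T_c\le|A_c|\le9\nu^2\|q_c\|_1+2D.$$

Call the elements of $A_c$ *items*, and let $J_c$ be a set of $T_c$ *slots*. All these sets are disjoint and linearly ordered. Put $A=\bigcup_c A_c$ and $J=\bigcup_c J_c$. The formula will say that $J_c$ is in bijection with $\{a\in A_c:\ell_a=1\}$.

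Introduce Boolean variables $z_a$ for $a\in A$, and $p_{ja},r_{ja},s_{ja}$ for $(j,a)\in J_c\times A_c$. Impose the following equations.

- **(E1)** $z_a=\ell_a(x)$.
- **(E2)** $r_{ja}=r_{j^-a}+p_{ja}$ and $s_{ja}=s_{ja^-}+p_{ja}$. Here $j^-,a^-$ are predecessors, and a summand with no predecessor is 0.
- **(E3)** $r_{ja}=z_a$ if $j$ is the last slot of $J_c$.
- **(E4)** $s_{ja}=1$ if $a$ is the last item of $A_c$.

Each equation involves at most three variables. Regard it as a condition on exactly three, adding arbitrary $x$-variables if needed. For each assignment to those three variables that violates the equation, include the clause forbidding that assignment.

Call the resulting 3-CNF $F(Q,D)$, and let $N$ be its number of variables. Then $N=O(Dk+\sum_c|A_c|^2)$, there are $O(N)$ clauses, and the construction takes time polynomial in $W$ and $D$.

**Lemma 2.** Each $q_c(U)$ is a rational linear combination of the clauses of $F(Q,D)$.

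*Proof.* A function of three Boolean variables is a linear combination of the indicators of the points where it is nonzero. So each of (E1)–(E4) holds modulo the linear span of the clauses. Modulo that span,
$$\sum_{a\in A_c}\ell_a\equiv\sum_{a\in A_c}z_a\equiv\sum_{j\in J_c,\,a\in A_c}p_{ja}\equiv T_c.\qquad∎$$

### 3.2 The transfer theorem

**Theorem 3.** Suppose $u\in[-1,1]^k$ satisfies $|q_c(u)|\le\eta\le1$ for all $c$. Then $F(Q,D)$ has a $(D,\ \eta(2N)^{6D})$-model.

*Proof.*

**Step 1: a functional on the $x$-variables.** Give block $i$ the knapsack functional with $\rho=\nu+u_i$, and let $K$ be the product of these functionals. The knapsack theorem applies with $t=\nu-1\ge8D$. Tensor products of positive semidefinite matrices are positive semidefinite, so
$$K[1]=1,\qquad K[f^2]\ge0\quad\text{if }\deg f\le8D.\tag{2}$$
The moments $\kappa_s=(\rho)_s/(2\nu)_s$ satisfy $s\kappa_s+(2\nu-s)\kappa_{s+1}=\rho\kappa_s$ for $s<2\nu$. Checking on monomials gives
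$$K[U_if]=u_iK[f]\quad\text{if }\deg f<2\nu.\tag{3}$$

**Step 2: extension to all variables.** A *matching* is an injective partial map $J\to A$ sending each $J_c$ into $A_c$. We view it as a set of pairs. For a matching $M$ and a set $B\subseteq A$, put
$$\operatorname{wt}(M)=\prod_c\frac1{(T_c)_{|M\cap(J_c\times A_c)|}},\qquad\ell_B=\prod_{a\in B}\ell_a.$$

Given $x$ and any matching $\mu$, let $p_{ja}$ indicate whether $(j,a)\in\mu$, and define $z,r,s$ by (E1) and (E2). All these values are Boolean. Thus every function $f$ on $\{0,1\}^N$ pulls back to a function of $(x,\mu)$.

By Möbius inversion, the pullback has a unique expansion $\sum_Mf_M(x)p_M$. Here $M$ ranges over matchings and $p_M$ is the indicator of $M\subseteq\mu$. Define
$$L[f]=\sum_M\operatorname{wt}(M)\,K[\ell_{\operatorname{im}M}\,f_M].$$
Then $L$ is linear and $L[1]=1$. We evaluate $L$ on the indicator that an equation is violated.

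- For (E1) and (E2), the pullback is zero.
- For (E3), it is $\ell_a+(1-2\ell_a)\sum_jp_{ja}$. The value of $L$ is $K[\ell_a]+K[(1-2\ell_a)\ell_a]=0$.
- For (E4), it is $1-\sum_ap_{ja}$. By (1) and (3), the value of $L$ is $-q_c(u)/T_c$.

All these values are at most $\eta$. It remains to show that $L$ is almost positive on squares.

**Step 3: an invariant square root.** Let $\mathcal M$ be the set of matchings with at most $D$ pairs, so $|\mathcal M|\le N^D$. For $M,M'\in\mathcal M$, let $G(M,M')=\operatorname{wt}(M\cup M')$ if $M\cup M'$ is a matching, and let $G(M,M')=0$ otherwise.

Call $S\subseteq A$ *full* if $|S\cap A_c|=T_c$ for all $c$. Let $G_S$ be the principal submatrix of $G$ on the matchings with image in $S$. If $\mu$ consists of independent uniform bijections $J_c\to S\cap A_c$, then $G_S$ is the second-moment matrix of the random variables $p_M$. Hence $G_S\succeq0$.

Let $H_S$ be the unique positive semidefinite square root of $G_S$. Its entries have magnitude at most 1, because the diagonal entries of $H_S^2=G_S$ are at most 1.

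Since $T_c\ge2D$, the images of any $M,M'\in\mathcal M$ lie in a common full set $S$. Define
$$H(M,M')=H_S(M,M').$$
We check that the choice of $S$ does not matter. Let $\Gamma=\prod_c\operatorname{Sym}(A_c)$. Every $\gamma\in\Gamma$ carries $G_S$ to $G_{\gamma S}$, so uniqueness of the square root gives
$$H_{\gamma S}(\gamma M,\gamma M')=H_S(M,M').$$
Any two full sets containing both images are related by some $\gamma$ that fixes those images pointwise. So $H$ is well defined, symmetric and $\Gamma$-invariant.

**Step 4: a counting identity.** Fix $M,M'\in\mathcal M$ and put $B=\operatorname{im}M\cup\operatorname{im}M'$. We claim that there is a polynomial $R_{M,M'}$, in one variable $\zeta_c$ per equation, such that
$$\sum_{P\in\mathcal M}H(P,M)H(P,M')\,\ell_{B\cup\operatorname{im}P}=\ell_B\cdot R_{M,M'}\big((q_c(U))_c\big)\tag{4}$$
for every Boolean $x$, and
$$\deg R_{M,M'}\le D,\qquad\|R_{M,M'}\|_1\le N^{2D},\qquad R_{M,M'}(0)=G(M,M').\tag{5}$$

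Split $\mathcal M$ into orbits of the pointwise stabilizer of $B$ in $\Gamma$. This group fixes $M$ and $M'$, so $H(P,M)H(P,M')$ has a constant value $h_O\in[-1,1]$ on each orbit $O$.

An orbit is specified by the pairs of $P$ whose item lies in $B$, together with the set of slots that $P$ sends outside $B$. Let $e_c(O)$ be the number of those slots in $J_c$. Define
$$R_{M,M'}(\zeta)=\sum_Oh_O\prod_c\big(T_c-|B\cap A_c|+\zeta_c\big)_{e_c(O)}.$$

If $\ell_B(x)=0$, both sides of (4) vanish. Otherwise, by (1), exactly $T_c-|B\cap A_c|+q_c(U)$ items $a\in A_c\setminus B$ have $\ell_a(x)=1$. The product for $O$ then counts the $P\in O$ with $\ell_{\operatorname{im}P}(x)=1$. This proves (4).

There are at most $N^D$ orbits. Each product has at most $D$ linear factors, each of coefficient norm at most $T_c+1\le N$. This gives the first two assertions of (5).

Finally, fix a full $S\supseteq B$. At $\zeta=0$, the product for $O$ counts the $P\in O$ with image in $S$. Therefore
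$$R_{M,M'}(0)=\sum_{P\in\mathcal M:\ \operatorname{im}P\subseteq S}H_S(P,M)H_S(P,M')=G(M,M').$$

**Step 5: almost positivity.** Let $\operatorname{Av}$ be the uniform average on $\{0,1\}^N$. Expand a polynomial $g$ of degree at most $D$ as
$$g=\sum_{|\alpha|\le D}\hat g(\alpha)\chi_\alpha,\qquad\chi_\alpha=\prod_{v\in\alpha}(1-2v).$$
Each factor $1-2v$ pulls back either to a $\pm1$-valued function of at most two $x$-variables, or to a signed sum of at most $2N$ terms of the form $1$ or $p_{ja}$. So $g$ pulls back to
$$\sum_i\omega_i\,\varphi_i(x)\,p_{M_i},$$
where $M_i\in\mathcal M$, each $\varphi_i$ is a $\pm1$-valued function of at most $2D$ variables, and $\sum_i|\omega_i|\le(2N)^D\sum_\alpha|\hat g(\alpha)|$. By Cauchy–Schwarz and Parseval,
$$\Big(\sum_i|\omega_i|\Big)^2\le(2N)^{3D}\operatorname{Av}[g^2].\tag{6}$$

Put $k_{ii'}=K[\ell_{\operatorname{im}M_i\cup\operatorname{im}M_{i'}}\,\varphi_i\varphi_{i'}]$. The argument of $K$ depends on at most $8D$ variables, so (2) and local positivity give $|k_{ii'}|\le1$. By the definition of $L$ and by (5),
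$$L[g^2]=\sum_{i,i'}\omega_i\omega_{i'}\,R_{M_i,M_{i'}}(0)\,k_{ii'}.$$

Now consider the sum of squares
$$\sigma=\sum_{P\in\mathcal M}\Big(\ell_{\operatorname{im}P}\sum_i\omega_iH(P,M_i)\,\ell_{\operatorname{im}M_i}\,\varphi_i\Big)^2.$$
Each squared polynomial has degree at most $6D$, so $K[\sigma]\ge0$. Expand $\sigma$, apply (4), and then apply (3) repeatedly. All degrees involved are at most $10D<2\nu$. We obtain
$$K[\sigma]=\sum_{i,i'}\omega_i\omega_{i'}\,R_{M_i,M_{i'}}\big((q_c(u))_c\big)\,k_{ii'}.$$
By (5) and $\eta\le1$, the two values of each $R_{M_i,M_{i'}}$ differ by at most $\eta N^{2D}$. With (6), this gives
$$L[g^2]\ge-\eta'\operatorname{Av}[g^2],\qquad\text{where }\eta'=\eta(2N)^{5D}.$$

**Step 6: the model.** Set $E=(L+\eta'\operatorname{Av})/(1+\eta')$. Then $E[1]=1$, and $E[g^2]\ge0$ whenever $\deg g\le D$. By Step 2, $E$ gives each violation indicator a value at most $\eta+\eta'\le\eta(2N)^{6D}$. Each clause is pointwise at most the violation indicator of its equation, and both are functions of the same three variables. Local positivity completes the proof. ∎

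## 4. Proof of Theorem A

Write $\theta_i=2^{-2^i}$, so that $\theta_0=1/2$ and $\theta_{i+1}=\theta_i^2$.

Take an SDF instance of length $\Lambda$ and put $m=\pi(\Lambda)+\Lambda$. We first scale it into the unit box. (A reduction of SDF to bounded instances also appears in [OF], which studies optimal faces of the Max-Cut relaxation.)

Use real variables $y_0,\dots,y_m$ and square matrices $Y,V$ of variables, with the equations
$$2y_0=1,\qquad y_{i+1}=y_i^2,\qquad Y=VV^{\mathsf T},\qquad\langle Z_i,Y\rangle=b_iy_m.$$
The last equations may have large coefficients. For each variable $v$ occurring in them, add variables $v^{(1)},\dots,v^{(\Lambda)}$ with $v^{(t+1)}=2v^{(t)}$, where $v^{(0)}=v$. Using binary expansions, rewrite those equations with coefficients in $\{0,\pm1\}$.

The resulting system $Q$ has weight $W=\Lambda^{O(1)}$. Let $F=F(Q,D)$ with $D=W$. Then $|F|\le D^{O(1)}$, so $D\ge|F|^\delta$ for an absolute constant $\delta>0$.

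**Feasible instances.** Choose a solution $X$ obeying the radius bound. Put $y_i=\theta_i$, $Y=\theta_mX$ and $V=Y^{1/2}$. Since $\theta_m\,2^\Lambda\,2^{2^{\pi(\Lambda)}}\le1$, this gives an exact solution of $Q$ with all coordinates in $[-1,1]$. By Theorem 3 with $\eta=0$ and Lemma 1, $F$ has no refutation of degree at most $D$.

**Infeasible instances.** Suppose $F$ has no basic refutation. We show that the instance is feasible.

Work in the space of functions of $x$ of degree at most 2. Let $\mathcal C$ be the convex cone generated by the squares of affine functions and by the functions $\pm q_c(U)$. By Lemma 2, $-1\notin\mathcal C$. Since $\mathcal C$ is a proper convex cone in a finite-dimensional space, some nonzero linear functional $E$ is nonnegative on it.

For $|\alpha|\le2$ we have $1\pm\chi_\alpha\in\mathcal C$, because $1\pm ff'=(f\pm f')^2/2$ for $\pm1$-valued affine functions $f,f'$. Hence $|E[\chi_\alpha]|\le E[1]$. As $E\ne0$, we may normalize so that $E[1]=1$.

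Identify each variable of $Q$ with its affine function $U_i$. Then
$$E[y_0]=\tfrac12,\qquad E[y_{i+1}]=E[y_i^2]\ge E[y_i]^2,$$
so $E[y_m]>0$. Also $E[Y]=E[VV^{\mathsf T}]\succeq0$ and $\langle Z_i,E[Y]\rangle=b_iE[y_m]$. Thus $E[Y]/E[y_m]$ is a feasible solution. This proves the second assertion of Theorem A.

**Equivalence.** For fixed $d\ge3$, take $D=\max(W,d)$. The construction reduces the complement of SDF to degree-$d$ refutability. Degree-$d$ refutability reduces to SDF by the usual Gram-matrix formulation.

The composition reduces the complement of SDF to SDF, a fact first proved by Ramana [Ra]. The same map therefore reduces SDF to its complement, and so all three problems are equivalent. ∎

The hardness extends to approximate optimization over satisfiable constraints. The *degree-$d$ SOS bound* for minimizing a variable $y$ is the supremum of the $\beta$ for which $y-\beta=\sum\lambda_ig_i^2+\sum h_CC$ in degree at most $d$.

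**Corollary 4.** Fix $d\ge4$. Given a satisfiable 4-CNF and a variable $y$, it is SDF-hard to distinguish whether this bound is 0 or 1.

*Proof.* Add a new variable $y$ positively to every clause of the formula $F$ above, so that $C$ becomes $(1-y)C$. The bound lies in $[0,1]$. Multiplying a basic refutation of $F$ by $1-y=(1-y)^2$ proves $y-1\ge0$ in degree 4. Conversely, setting $y=0$ in a proof with $\beta>0$ gives a refutation of $F$ of degree at most $d$. ∎

## 5. Proof of Theorem C

Call a system *triangular* if it consists of $2u_0=1$ and equations $u_i=f_i(u_0,\dots,u_{i-1})$, where the $f_i$ are integer polynomials of degree at most 2. It has a unique solution $u^*$, which is rational.

**Lemma 5.** Let $Q$ be a triangular system together with an equation $u_j=0$, where $u_j^*\ne0$. Then $F(Q,D)$ has a PC refutation of degree 3 and polynomial monomial size.

*Proof.* By Lemma 2, every $q_c(U)$ is derivable. We derive $U_i-u_i^*$ by induction on $i$. The polynomial $f_i(U)-f_i(u^*)$ is a sum of affine multiples of the earlier polynomials $U_t-u_t^*$. Adding $U_i-f_i(U)$ gives $U_i-u_i^*$. Finally, subtract $U_j-u_j^*$ from $U_j$ and divide by $u_j^*$. ∎

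Given an EquSLP instance, represent the value of each gate as a quotient $a/b$ of two variables. Represent the input 1 by $(u_0,u_0)$. For a product use $(aa',bb')$, and for a sum or difference use $(ab'\pm a'b,bb')$. This is a triangular system, and by induction $|a|\le1/2$ and $0<b\le1/2$ at every gate.

Add the equation that the output numerator is zero, and take $D=d$. If the output is nonzero, Lemma 5 gives a degree-3 refutation. If it is zero, Theorem 3 and Lemma 1 exclude refutations of degree at most $d$.

Conversely, the functions derivable in degree $d$ form the least linear space that contains the clauses and contains $vp$ whenever $v$ is a variable and $p$ is a member of degree below $d$. As in [CEI], Gaussian elimination computes this space with $n^{O(d)}$ arithmetic operations and zero tests. Store numerators and denominators as gates of a growing circuit, and answer the zero tests with the EquSLP oracle. ∎

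## 6. Proof of Theorem B

### 6.1 The squaring chain

Let $Q_m$ be the system
$$2u_0=1,\qquad u_{i+1}=u_i^2\quad(0\le i<m),\qquad u_m=0.$$
Put $F_{m,D}=F(Q_m,D)$. It has $N=O(mD^4)$ variables. By Lemma 5, it has a degree-3 PC refutation of polynomial monomial size.

It also has a rational basic SOS refutation of polynomial monomial size. Put $e_i=U_i/\theta_i-1$. Modulo the span of the clauses, $e_0\equiv0$, $e_{i+1}\equiv2e_i+e_i^2$ and $e_m\equiv-1$. Therefore
$$-1\equiv\sum_{i<m}2^{m-1-i}e_i^2.$$

On the other hand, the point $u_i=\theta_i$ violates only the last equation, and only by $2^{-2^m}$. By Theorem 3, if $m\ge D$ and $m$ is sufficiently large, then
$$F_{m,D}\text{ has a }(D,\varepsilon_m)\text{-model},\qquad\varepsilon_m=2^{-2^{m-1}}.\tag{7}$$

Lemma 1 now forces doubly exponential coefficients up to degree $D$. We next remove the degree restriction, and then reduce the number of variables.

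Both steps preserve the upper bounds, for the following reason. Call $F'$ a *$w$-local image* of $F$ if Boolean functions of the variables of $F'$ can be substituted for the variables of $F$ so that each clause $C\in F$ has a set $I_C$ of at most $w$ variables with two properties:

- the functions substituted into $C$ depend only on $I_C$;
- every assignment to $I_C$ that falsifies the substituted $C$ falsifies a clause of $F'$ whose variables lie in $I_C$.

The substituted $C$ is then a sum of at most $2^w$ terms of degree at most $w$, each a multiple of a clause of $F'$. Substituting into the two refutations above shows that every $w$-local image of $F_{m,D}$ has SOS and PC refutations of degree at most $3w$ and monomial size $2^{O(w)}N^{O(1)}$.

### 6.2 Removing the degree restriction

We use two transformations of a CNF $F$. The first is the standard XOR substitution (see [B]). The second preserves width 3.

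**The formula $F^\oplus$.** Replace each variable $v$ by $v'\oplus v''$. Replace a clause of width $w$ by the $2^w$ clauses of width $2w$ that forbid its falsifying assignments.

**The formula $F^\circ$.** Here every clause of $F$ must have exactly three variables. For each clause $C$, take a selector variable $s_C$ and include two copies of $C$ on fresh variables $v_{C,0}$ and $v_{C,1}$, where $v$ ranges over the variables of $C$. For each pair of distinct clauses $C,C'$ and bits $b,b'$, take a new link variable $t$. Include the clauses expressing
$$(s_C=b\wedge s_{C'}=b')\to t,\qquad t\to(v_{C,b}=v_{C',b'})\quad\text{for each common variable }v.$$

The formula $F^\circ$ is a 3-CNF of size $O(|F|^2)$. It is an $O(1)$-local image of $F$: fix a clause containing $v$, and substitute for $v$ its copy chosen by that clause's selector. The link clauses force all selected copies of $v$ to agree.

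**Lemma 6.** Let $F$ have width at most $D/2$ and a $(D,\varepsilon)$-model, where $D\ge6$. Every SOS or PC refutation of $F^\oplus$ or $F^\circ$ with fewer than $(5/4)^{D/6}$ distinct terms satisfies the corresponding inequality of Lemma 1, whatever its degree.

*Proof.* We randomly replace variables by constants or by literals of $F$.

For $F^\oplus$, independently for each $v$, choose one of $v',v''$ at random. Set it to a random bit $b$, and replace the other by $v\oplus b$. Each pair mentioned by a term makes that term zero with probability at least $1/4$.

For $F^\circ$, choose the selectors uniformly and independently. Set each link variable to the truth value of its premise. In the selected copy of each clause, replace $v_{C,b}$ by $v$. Give the other copy an independent uniformly random satisfying assignment. Each clause whose copied variables occur in a term makes that term zero with probability at least $\frac12\cdot\frac37>\frac15$, independently of the other clauses.

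In both cases, every clause becomes either zero or a clause of $F$. A term whose image involves more than $D/2$ variables mentions more than $D/6$ pairs, or copied variables of more than $D/6$ clauses. So a given term has a nonzero image on more than $D/2$ variables with probability at most $(4/5)^{D/6}$.

By the union bound, some outcome leaves only terms of degree at most $D/2$, after repeated literals are deleted. The image is a refutation of $F$ of degree at most $D$. The sum $\sum_C\|h_C\|_1$, the number of lines and the bound $B$ do not increase. Apply Lemma 1. ∎

A refutation of bit size $b$ has at most $b$ terms and lines, and all its numbers have magnitude at most $2^b$. For $\varepsilon=\varepsilon_m$, either inequality of Lemma 1 then implies $b(b+1)\ge2^{m-2}$. So in the setting of Lemma 6, with $\varepsilon=\varepsilon_m$, every refutation has bit size at least
$$\min\{(5/4)^{D/6},\ 2^{m/2-2}\}.\tag{8}$$

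**Proof of Theorem B(a).** Take $(F_{D,D})^\circ$, which has size $D^{O(1)}$. The upper bounds follow from Section 6.1. By (7) and (8), every refutation has bit size $2^{\Omega(D)}$. ∎

### 6.3 Reducing the number of variables

We combine Razborov's XOR substitution with recycled variables [Rz] with the parity functional of Grigoriev [Gr2] and Schoenebeck [S].

**Lemma 7.** Let $F$ be a 3-CNF in $N$ variables with a $(D,\varepsilon)$-model, where $D\ge24$. Let $\Delta$ be a positive multiple of 4 and $n_0$ a positive integer with
$$N\,(32\Delta D/n_0)^{\Delta/4}\le1/4.\tag{9}$$
Then $F$ has a $3\Delta$-local image $F'$ in $n_0$ variables, of width at most $3\Delta$ and with at most $2^{3\Delta}|F|$ clauses, that has a $(\Delta D/4,\varepsilon)$-model.

*Proof.* For each $i\in[N]$, draw $\Delta$ independent uniform elements of $[n_0]$. Let $\alpha_i$ be the set of those drawn an odd number of times. Let $\alpha_S$ be the symmetric difference of the sets $\alpha_i$ with $i\in S$.

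Fix $S$ of size $s$, where $1\le s\le2D$. The probability that at least $\Delta s/4$ of its draws repeat an earlier one is at most
$$2^{\Delta s}(2\Delta D/n_0)^{\Delta s/4}=(32\Delta D/n_0)^{\Delta s/4}.$$
If there are fewer repeats, at least $\Delta s/2$ elements are drawn exactly once. By (9), the union bound over all $S$ is at most $\sum_{s\ge1}4^{-s}<1$. So we can fix the sets so that
$$|\alpha_S|\ge\Delta|S|/2\qquad\text{whenever }|S|\le2D.\tag{10}$$

Replace the $i$th variable of $F$ by the parity of the new variables indexed by $\alpha_i$. Expand each substituted clause into the clauses forbidding its falsifying assignments. This defines $F'$. Under the substitution, $\chi_S$ becomes $\chi_{\alpha_S}$.

Let $E$ be the given model. Define $E'[\chi_\beta]=E[\chi_S]$ if $\beta=\alpha_S$ for some $S$ with $|S|\le D$, and $E'[\chi_\beta]=0$ otherwise. By (10), such an $S$ is unique. In particular $E'[1]=1$.

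For sets $\beta,\beta'$ of size at most $\Delta D/4$, write $\beta\sim\beta'$ if $\beta\triangle\beta'=\alpha_S$ for some $|S|\le D$. By (10),
$$|S|\le2D\ \text{ and }\ |\alpha_S|\le\Delta D/2\quad\Longrightarrow\quad|S|\le D.\tag{11}$$
Hence $\sim$ is an equivalence relation.

Choose a representative $\beta_0$ in each class. For $\beta$ in that class, write $\beta\triangle\beta_0=\alpha_{S_\beta}$ with $|S_\beta|\le D$. By (11), $E'[\chi_\beta\chi_{\beta'}]=E[\chi_{S_\beta}\chi_{S_{\beta'}}]$ within a class. Between classes the value is zero. Thus, for $\deg g\le\Delta D/4$,
$$E'[g^2]=\sum_{\text{classes }O}E\Big[\Big(\sum_{\beta\in O}\hat g(\beta)\chi_{S_\beta}\Big)^2\Big]\ge0.$$

Finally, $E'$ gives each substituted clause $C$ the value $E[C]\le\varepsilon$. Every clause of $F'$ is pointwise at most a substituted clause, and both depend on the same at most $3\Delta\le\Delta D/4$ variables. Local positivity completes the proof. ∎

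### 6.4 Proof of Theorem B(b) and B(c)

Put $n_0=\lfloor n/2\rfloor$. Apply Lemma 7 to $F_{m,D}$ with the model (7), and take $(F')^\oplus$. This formula has at most $n$ variables, width at most $6\Delta$, and $2^{O(\Delta)}N$ clauses.

It is a $6\Delta$-local image of $F_{m,D}$. So it has SOS and PC refutations of degree at most $18\Delta$ and monomial size $2^{O(\Delta)}N^{O(1)}$. Since $D\ge24$, the width of $F'$ is at most half of $\Delta D/4$. Hence Lemma 6 and (8) apply with $\Delta D/4$ in place of $D$.

**Part (b).** Take
$$m=\lceil2n^a\rceil,\qquad D=\lceil n^{1-\xi/2}\rceil,\qquad\Delta=4\lceil2(a+5)/\xi\rceil,\qquad d=18\Delta.$$
Then $N=O(n^{a+4})$ and $(32\Delta D/n_0)^{\Delta/4}=O(n^{-a-5})$, so (9) holds for large $n$. Also $(5/4)^{\Delta D/24}>2^{n^{1-\xi}}$ for large $n$.

By Lemma 6, an SOS refutation with fewer than $2^{n^{1-\xi}}$ distinct terms has $\sum_C\|h_C\|_1\ge2^{2^{m-1}}$. This sum involves at most $n^{O(1)}2^{n^{1-\xi}}$ coefficients. So one of them has magnitude at least $2^{2^{n^a}}$.

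**Part (c).** Take
$$m=n,\qquad\Delta=4\lceil6\log_2n\rceil,\qquad D=\lfloor n_0/(64\Delta)\rfloor.$$
Then $N=O(n^5)$ and $(32\Delta D/n_0)^{\Delta/4}\le n^{-6}$, so (9) holds for large $n$. We have $2^{O(\Delta)}=n^{O(1)}$ and $\Delta D/4=\Omega(n)$. By (8), every refutation has bit size $2^{\Omega(n)}$. ∎

**Optimality.** Apply the radius bound to the Gram-matrix formulation. It shows that a CNF in $n$ variables with a degree-$d$ SOS refutation has one with real coefficients of magnitude at most $2^{2^{n^{O(d)}}}$. Part (b), with $\xi$ fixed, gives the matching lower bound $2^{2^{n^{\Omega(d)}}}$.

Every unsatisfiable CNF also has SOS and PC refutations of bit size $2^{O(n)}$, obtained by summing the indicators of all assignments. This matches part (c).
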